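\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Sharp endpoint estimates for Riesz transforms]
{Sharp endpoint estimates for Riesz transforms\\ of any order: Ornstein--Uhlenbeck semigroups\\ and general nonreversible diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Riesz transforms of the operator $\Delta+b\cdot\nabla$ with respect to its invariant probability measure. The drift $b$ is a smooth vector field with bounded derivatives, and need be neither linear nor a gradient. We prove that the transform of order $k$ maps $L(\log L)^{(k-2)_+/2}$ into weak $L^1$, with a bound independent of the dimension. If the measure has Gaussian tails, the exponent cannot be lowered, and weak type $(1,1)$ holds precisely for $k\le2$. In particular, we obtain the endpoint form of Meyer's inequalities in every order, for all nondegenerate Ornstein--Uhlenbeck semigroups and on Wiener space.
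\end{abstract}

\maketitle

\section{Introduction}

Our subject is the behaviour near $L^1$ of the Riesz transforms of the diffusion operator
\[
Lf=\Delta f+b\cdot\nabla f
\]
in $\R^n$, $n\ge1$. We write $\nabla^jf$ for the tensor of all derivatives of order $j$, and $|\cdot|$ for the Hilbert--Schmidt norm. Two assumptions are made throughout:
\begin{enumerate}
\item[(h1)] $b$ is smooth, and for each $j\ge1$
\[
K_j=\sup_{x\in\R^n,\ |\xi|=1}\big|\nabla^j(b\cdot\xi)(x)\big|<\infty;
\]
\item[(h2)] the transition semigroup $(P_t)$ of the equation $dX_t=b(X_t)\,dt+\sqrt2\,dB_t$, where $B_t$ is Brownian motion, has an invariant probability measure $\mu$.
\end{enumerate}
Thus $K=K_1$ is the Lipschitz constant of $b$. In general $L$ is not symmetric, and there is no formula for $\mu$ or for the kernel of $P_t$.

Put $P_0^\perp f=f-\int f\,d\mu$. For a fixed $m\ge0$, the Riesz transform of order $k\ge1$ is
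\[
R_k=\nabla^k(m-L)^{-k/2}P_0^\perp .
\]
When $m=0$, and only then, we add a stability assumption:
\begin{enumerate}
\item[(h3)] there are $A,\sigma>0$ such that $|\nabla P_tf|\le Ae^{-\sigma t}P_t|\nabla f|$ for $t>0$ and $f\in C_b^1$.
\end{enumerate}
It holds, for instance, if $\xi\cdot\nabla b(x)\xi\le-\sigma|\xi|^2$.

The basic example is the Ornstein--Uhlenbeck operator $\frac12\tr(Q\nabla^2)+Bx\cdot\nabla$, where $Q$ is positive definite and the spectrum of the real matrix $B$ lies in the open left half-plane. The substitution $x=(Q/2)^{1/2}y$ turns it into $L$, with $b(y)=B'y$ and $B'=Q^{-1/2}BQ^{1/2}$. Here $K=\|B'\|$ and $K_j=0$ for $j\ge2$, and (h3) follows from $\|e^{tB'}\|\le Ae^{-\sigma t}$. Systems of diffusions with smooth interactions of finite range give nonlinear examples in which the $K_j$ do not grow with $n$.

\medskip
We recall the results closest to ours. In the standard case $b(x)=-x$, Meyer \cite{Me} proved that $R_k$ is bounded on $L^p(\mu)$, $1<p<\infty$, uniformly in $n$. In a fixed dimension, $R_k$ is then of weak type $(1,1)$ exactly when $k\le2$; see \cite{FGS,GMST,PS}. A weighted substitute for $k\ge3$ is given in \cite{FHS}. For a constant drift in fixed dimension, the space $L(\log L)^{(k-2)/2}$ appears in the work of Li and Sj\"ogren \cite{LS}. General linear drifts were treated in $L^p$ by Mauceri and Noselli \cite{MN}. Casarino, Ciatti and Sj\"ogren \cite{CCS} then showed, by a close study of the Mehler kernel, that order $2$ is the threshold for the weak type for every linear drift. Their constants depend on $n$, and their paper is our starting point.

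Recently Ouyang, Spector and Stockdale \cite{OSS} used an obstacle problem to get a dimension-free weak type bound for the Euclidean Riesz transform. The method was carried over to manifolds in \cite{CJLL} and to the standard Gaussian $R_1$ in \cite{GM}. Abstract versions, which go back to Br\'ezis and Strauss \cite{BS} and allow nonsymmetric generators, are found in \cite{Ou,BHV}. These results need an $L^2$ bound as input. They also need $(m-L)^{k/2}$ to generate contractions of $L^1$, which confines them to $k\le2$. We know of no dimension-free weak type estimate for the Gaussian tensors $R_k$ with $k\ge3$, even in the standard case.

\medskip
Set
\[
\Phi_\theta(r)=r\log^\theta(e+r),\qquad \theta_k=\max(k-2,0)/2 .
\]
The following is our main result.

\begin{theorem}\label{main}
Assume {\rm(h1)} and {\rm(h2)}, and also {\rm(h3)} if $m=0$. For every $k\ge1$, $f\in L^2(\mu)$ and $\lambda>0$,
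\begin{equation}\label{endpoint}
\mu\{|R_kf|>\lambda\}\le C\int\Phi_{\theta_k}\big(|f|/\lambda\big)\,d\mu .
\end{equation}
Moreover, $\|R_kf\|_{L^p(\mu)}\le C(p-1)^{-1-\theta_k}\|f\|_{L^p(\mu)}$ for $1<p\le2$. The constant $C$ depends only on $k$, on $K_1,\dots,K_{\max(1,k-2)}$, and on $m$ if $m>0$ or on $A$ and $\sigma$ if $m=0$. In particular, it does not depend on $n$.
\end{theorem}

By density, $R_k$ and \eqref{endpoint} extend to $L(\log L)^{\theta_k}$. The next theorem shows that the threshold found in \cite{CCS} has nothing to do with the linearity of the drift.

\begin{theorem}\label{sharp}
Suppose in addition that $\int e^{a|x|^2}d\mu<\infty$ for some $a>0$, and let $k\ge3$. Then the norm of $R_k$ on $L^p(\mu)$ is at least $c(p-1)^{-k/2}$ for $1<p\le2$, with an absolute $c>0$. Inequality \eqref{endpoint} fails if $\Phi_{\theta_k}$ is replaced by a nondecreasing function $\Psi$ with $\Psi(0)=0$ and $\Psi(r)=o(\Phi_{\theta_k}(r))$ as $r\to\infty$. Consequently, $R_k$ is of weak type $(1,1)$ for $k=1,2$ and for no other $k$.
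\end{theorem}

Both theorems apply, with $m=0$, to all the Ornstein--Uhlenbeck operators above. One can also let $n\to\infty$.

\begin{corollary}
Let $\gamma$ be the standard Gaussian measure on $\R^{\mathbb N}$, $D$ the Malliavin derivative and $\mathcal N$ the number operator. For $k\ge1$, $f\in L^2(\gamma)$ and $\lambda>0$,
\[
\gamma\{|D^k\mathcal N^{-k/2}P_0^\perp f|>\lambda\}\le C_k\int\Phi_{\theta_k}(|f|/\lambda)\,d\gamma ,
\]
and the exponent $\theta_k$ is optimal.
\end{corollary}

Indeed, for functions of finitely many variables this is the case $b(x)=-x$. Such functions are dense in $L^2(\gamma)$, where the operator is bounded.

\medskip
The proof of Theorem \ref{main} has two main ingredients. The first is the inequality
\begin{equation}\label{CZ}
\int|\nabla^2u|^2d\mu\le2\int|Lu|^2d\mu+6K\int|\nabla u|^2d\mu .
\end{equation}
Second-order estimates of this kind are known for linear drifts \cite{MPRS} and for gradient systems \cite{DL}, where $\mu$ is explicit; see the discussion in \cite{Lo}. We obtain \eqref{CZ} from an extremal problem, without any pointwise information about $\mu$. The orders $1$ and $2$ then follow by the obstacle method, and the even orders by composition and extrapolation.

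For $k=3$, composition loses half a logarithm, and the second ingredient recovers it. We kill the diffusion at a rate given by the solution of the obstacle problem. A particle is killed only once, and this allows us to sum over all time scales. The remaining derivative is paid for by the dissipation of an entropy. The killing is in the spirit of Rost's filling scheme \cite{Rost}, and the use of a convex function comes from Stein's treatment of square functions \cite{St}.

\medskip
The paper is arranged as follows. Section \ref{prel} collects facts about $L$ and defines its negative powers. Inequality \eqref{CZ} is proved in Section \ref{L2}, and the orders $1$ and $2$ are treated in Section \ref{low}. After some reductions in Section \ref{red}, we deal with $k=3$ in Section \ref{three} and with $k>3$ in Section \ref{high}. Section \ref{lower} contains the proof of Theorem \ref{sharp}.

The letters $c$ and $C$ stand for positive constants which depend only on the parameters listed in Theorem \ref{main}. We write $x\lesssim y$ for $x\le Cy$, and $x\simeq y$ for a two-sided estimate. Bounds written with $O(\cdot)$ are only qualitative, and may depend on $n$ and $b$.

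\section{Notation and preliminaries}\label{prel}

By $\|\cdot\|_p$ we mean the norm of $L^p=L^p(\mu)$, and by $\|\cdot\|$ and $\ip\cdot\cdot$ the norm and scalar product of $L^2$. Functions are real, or take values in a finite-dimensional Euclidean space. Scalar operators act on each component, so that $|Uv|\le U|v|$ if $U$ preserves positivity. The space $W^{j,2}(\mu)$ consists of the functions whose weak derivatives of order at most $j$ belong to $L^2$.

The following facts are standard \cite{BKRS,LB}. The measure $\mu$ has a smooth positive density $\rho$, and $\Delta\rho=\dv(b\rho)$. The $P_t$ form a strongly continuous semigroup of positive contractions of $L^p$, $1\le p<\infty$. If $f\in C_c^\infty$, then $\int_0^\infty e^{-t}P_tf\,dt$ is a bounded classical solution of $u-Lu=f$. Differentiation of the stochastic flow gives
\begin{equation}\label{flow}
|\nabla P_tf|\le e^{Kt}P_t|\nabla f|,\qquad f\in C_b^1 .
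\end{equation}

The symmetric part of $L$ is $S=\Delta+\nabla\log\rho\cdot\nabla$. This means that for test functions
\begin{equation}\label{sym}
\ip{Lf}{g}+\ip{f}{Lg}=2\ip{Sf}{g}=-2\ip{\nabla f}{\nabla g}.
\end{equation}
Fix $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ in the unit ball, and let $\chi_R(x)=\chi(x/R)$ for $R\ge1$. Since $b$ grows at most linearly,
\begin{equation}\label{cut}
|L\chi_R|+R|\nabla\chi_R|=O(1)\,\one_{\{|x|\ge R\}} .
\end{equation}

\begin{lemma}\label{domain}
The generator of $(P_t)$ in $L^2$ is $L$ with domain
\[
D(L)=\{v\in L^2\cap W^{2,2}_{\rm loc}:Lv\in L^2\},
\]
and $C_c^\infty$ is a core. If $v\in D(L)$ and $\Phi\in C^2(\R)$ has bounded second derivative, then $\nabla v\in L^2$ and
\begin{equation}\label{chain}
-\ip{Lv}{\Phi'(v)}=\int\Phi''(v)|\nabla v|^2d\mu .
\end{equation}
\end{lemma}

\begin{proof}
For $v\in C_c^\infty$, \eqref{chain} says that $\int L\Phi(v)\,d\mu=0$. Mollification extends it to compactly supported $v\in W^{2,2}$. Let $v$ be in the set displayed above. Then
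\[
\|\nabla(\chi_Rv)\|^2=-\ip{\chi_RLv+vL\chi_R}{\chi_Rv}-2\ip{v\nabla\chi_R}{\nabla(\chi_Rv)}+2\|v\nabla\chi_R\|^2 .
\]
By \eqref{cut} the left side stays bounded as $R\to\infty$, so $\nabla v\in L^2$. It follows that $L(\chi_Rv)\to Lv$ in $L^2$. The operator with this domain is closed, by local elliptic estimates. It is therefore the closure of its restriction to $C_c^\infty$, and it satisfies \eqref{chain}. In particular it is dissipative. Its resolvent at $1$ agrees on $C_c^\infty$ with that of the generator, so the two operators coincide.
\end{proof}

\begin{lemma}\label{unique}
Every smooth positive solution $\tilde\rho$ of $\Delta\tilde\rho=\dv(b\tilde\rho)$ in $\R^n$ is a multiple of $\rho$.
\end{lemma}

\begin{proof}
The quotient $h=\tilde\rho/\rho$ satisfies $L^*h=0$, where $L^*=2S-L$ is the formal adjoint. Hence $L^*(1+h)^{-1}=2|\nabla h|^2(1+h)^{-3}$, and
\[
2\int\chi_R\frac{|\nabla h|^2}{(1+h)^3}\,d\mu=\int\frac{L\chi_R}{1+h}\,d\mu .
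\]
The right side tends to $0$ by \eqref{cut}, and so $\nabla h=0$.
\end{proof}

If (h3) holds, then $P_tf\to\int f\,d\mu$ for $f\in C_c^\infty$, and
\[
\|P_0^\perp f\|^2=2\int_0^\infty\|\nabla P_tf\|^2dt\le\nu^{-1}\|\nabla f\|^2,\qquad \nu=\sigma/A^2 .
\]
This Poincar\'e inequality extends to $D(L)$ and gives $\|P_tP_0^\perp f\|\le e^{-\nu t}\|f\|$. When (h3) is not assumed we put $\nu=0$. Write $G_s=s-L$ and $G=G_1$. For $f\in L^2$ and $l=1,2,\dots$, the integral
\begin{equation}\label{ul}
u_l=G_m^{-l/2}P_0^\perp f=\frac1{\Gamma(l/2)}\int_0^\infty t^{l/2-1}e^{-mt}P_tP_0^\perp f\,dt
\end{equation}
converges in $L^2$, and by definition $R_kf=\nabla^ku_k$. We shall also use the resolvents
\[
J_t=(1+tG)^{-1},\qquad t>0 .
\]
They are positive, with norm at most $(1+t)^{-1}$ on each $L^p$, $1\le p\le\infty$.

\begin{lemma}\label{grad}
For $1<p\le2$, $t>0$ and $f\in L^2$,
\begin{align}
e^{-mt}\|\nabla P_tf\|_p&\lesssim\big((p-1)t\big)^{-1/2}e^{-ct}\|f\|_p,\label{gradP}\\
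\|\nabla J_tf\|_p&\lesssim\big((p-1)t\big)^{-1/2}\|f\|_p .\label{gradJ}
\end{align}
Estimate \eqref{gradP} also holds with $m$ replaced by $1$, and \eqref{gradJ} also holds for vector-valued $f$.
\end{lemma}

\begin{proof}
It suffices to take $f\in C_c^\infty$. The function $\Phi(r)=(r^2+\varepsilon)^{p/2}$ satisfies $\Phi''\ge(p-1)\Phi^{1-2/p}$. H\"older's inequality and \eqref{chain} give, for $v=P_sf$,
\[
(p-1)\|\nabla v\|_p^2\le\Big(\int\Phi(v)\,d\mu\Big)^{2/p-1}\Big(-\frac d{ds}\int\Phi(v)\,d\mu\Big).
\]
Integrating and letting $\varepsilon\to0$, we get $(p-1)\int_0^t\|\nabla P_sf\|_p^2\,ds\le\|f\|_p^2$. For $s<t\le1$, \eqref{flow} shows that $\|\nabla P_tf\|_p\le e^K\|\nabla P_sf\|_p$. This proves \eqref{gradP} for $t\le1$. For $t>1$, write $P_t=P_1P_{t-1}$ if $m>0$. If $m=0$, write $P_t=P_{t-1}P_1$ and use (h3).

Now \eqref{gradJ} follows from $J_t=t^{-1}\int_0^\infty e^{-s/t}e^{-s}P_s\,ds$. For $f=(f_i)$, apply it to $\sum g_if_i$ with independent standard Gaussian variables $g_i$, and use the Kahane--Khintchine inequality.
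\end{proof}

\section{An $L^2$ estimate for the second derivatives}\label{L2}

Let $M(x)$ be the matrix $(\partial_ib_j(x))$, whose operator norm is at most $K$. We have $\nabla Lg=L\nabla g+M\nabla g$ and $\ip{Sf}{Lg}=-\ip{\nabla f}{\nabla Lg}$. Together with \eqref{sym}, these give Bochner's identity in the form
\begin{equation}\label{boch}
\ip{Sf}{Lg}+\ip{Lf}{Sg}=2\ip{\nabla^2f}{\nabla^2g}-\ip{(M+M^*)\nabla f}{\nabla g}.
\end{equation}
In particular,
\begin{equation}\label{boch2}
\|\nabla^2g\|^2\le\ip{Sg}{Lg}+K\|\nabla g\|^2 .
\end{equation}
To use this we must control $S$, whose drift $\nabla\log\rho$ is unknown.

\begin{proposition}\label{key}
For all $u\in C_c^\infty$, one has $\|Su\|^2\le2\|\nabla^2u\|^2+7K\|\nabla u\|^2$.
\end{proposition}

\begin{proof}
We first prove the inequality for smooth functions on a flat torus. There $b$ is a smooth periodic field with Lipschitz constant at most $K$, and $\rho$ is the invariant density. Formulas \eqref{sym}, \eqref{boch} and \eqref{boch2} remain valid. Define
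\[
q(f,g)=\ip{Sf}{Sg}-2\ip{\nabla^2f}{\nabla^2g}=\ip{2S\nabla f-\nabla Sf}{\nabla g}.
\]
Integration by parts shows that $q(f,f)=-\|\nabla^2f\|^2-\ip{(\nabla^2\log\rho)\nabla f}{\nabla f}$. By Rellich's theorem, the supremum $\kappa$ of $q(f,f)/\|\nabla f\|^2$ over nonconstant $f\in W^{2,2}$ is attained at some $u$. The Euler--Lagrange equation is elliptic of order four, so $u$ is smooth. We assume $\kappa>0$, and shall show that $\kappa\le7K$.

Put
\[
v=\nabla u,\qquad X=S\nabla u,\qquad Y=\nabla Su,\qquad Z=\nabla Lu=Lv+Mv .
\]
The Euler--Lagrange equation says that $\ip{2X-Y-\kappa v}{\nabla g}=0$ for all smooth $g$. We take in turn $g=u$, $g=Su$ and $g=Lu$, and obtain
\begin{align}
\|Su\|^2&=2\|\nabla v\|^2+\kappa\|v\|^2,\label{e1}\\
\|X-Y\|^2&=\|X\|^2+\kappa\|Su\|^2,\label{e2}\\
2\ip XZ&=\ip YZ-\kappa\|\nabla v\|^2+\kappa\ip{Mv}{v}.\label{e3}
\end{align}
With $f=Su$ and $g=u$, identity \eqref{boch} becomes
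\begin{equation}\label{e4}
\ip YZ=2\ip XY-\|Y\|^2+\ip{(M+M^*)v}{Y}.
\end{equation}

By the definition of $\kappa$ and \eqref{boch2}, every smooth $g$ satisfies
\[
\|Sg\|^2\le2\ip{Sg}{Lg}+(\kappa+2K)\|\nabla g\|^2 .
\]
Apply this to the derivatives $\partial_ju$ and sum over $j$. The result is
\[
\|X\|^2\le2\ip XZ-2\ip X{Mv}+(\kappa+2K)\|\nabla v\|^2 .
\]
When we insert \eqref{e3} and \eqref{e4}, the terms $\kappa\|\nabla v\|^2$ cancel. Using \eqref{e1}, we are left with
\begin{equation}\label{e5}
\|X-Y\|^2\le2K\|v\|\big(\|X\|+\|Y\|\big)+K\|Su\|^2 .
\end{equation}
Let $d=\|X-Y\|$. From \eqref{e1} and \eqref{e2} we read off
\[
\|X\|\le d,\qquad\|Y\|\le2d,\qquad0<\kappa^2\|v\|^2\le\kappa\|Su\|^2\le d^2 .
\]
So \eqref{e5} gives $d^2\le7Kd^2/\kappa$, that is, $\kappa\le7K$.

We return to $\R^n$. Compose $b$ in each variable with the $4R$-periodic sawtooth function which has slopes $\pm1$ and equals $t$ on $[-R,R]$. Then mollify at scale $1/R$. This produces smooth periodic fields $b_R$, with Lipschitz constant at most $K$, which converge to $b$ in $C^\infty_{\rm loc}$. Let $\rho_R$ be the periodic invariant density, scaled so that $\rho_R(0)=\rho(0)$. By Harnack's inequality and Schauder estimates, a subsequence of $(\rho_R)$ converges in $C^2_{\rm loc}$ to a positive solution of $\Delta\tilde\rho=\dv(b\tilde\rho)$. Lemma \ref{unique} shows that $\tilde\rho=\rho$. For large $R$, a given $u\in C_c^\infty$ can be regarded as a function on the torus. The inequality is homogeneous in the density, so it passes to the limit.
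\end{proof}

Proposition \ref{key} and \eqref{boch2} give $\|Su\|^2\le2\ip{Su}{Lu}+9K\|\nabla u\|^2$, whence
\begin{equation}\label{Su}
\|Su\|^2\le4\|Lu\|^2+18K\|\nabla u\|^2 .
\end{equation}
Since $\ip{Su}{Lu}\le\frac14\|Su\|^2+\|Lu\|^2$, another use of \eqref{boch2} yields \eqref{CZ}. By Lemma \ref{domain}, both \eqref{CZ} and \eqref{Su} hold for all $u\in D(L)$, if $S$ is understood as its Friedrichs extension.

\section{Riesz transforms of order 1 and 2}\label{low}

We begin with the decomposition of \cite{BS,OSS,Ou,BHV}. On a probability space it has a short proof.

\begin{lemma}\label{obst}
Let $-\cG$ generate a strongly continuous semigroup on a space of vector-valued $L^2$ functions. Assume that $\|e^{-t\cG}v\|\le e^{-\varepsilon t}\|v\|$ for some $\varepsilon>0$, and that $\|e^{-t\cG}v\|_1\le\|v\|_1$. Given $f\in L^2$ and $\tau>0$, there exist $u\in D(\cG)$ and $g$ such that
\[
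f=\cG u+g,\qquad|g|\le\tau,\qquad g=\tau u/|u|\ \text{ on }\{u\ne0\},\qquad\|g\|_1\le\|f\|_1 .
\]
In particular, $\tau\mu\{u\ne0\}\le\|f\|_1$ and $\|g\|^2\le\tau\|f\|_1$.
\end{lemma}

\begin{proof}
The operator $\cG$ is maximal monotone and strongly monotone. The convex functional $\tau\|\cdot\|_1$ is continuous on $L^2$. The sum of $\cG$ and its subdifferential is therefore maximal monotone \cite{Ro}, and being strongly monotone it is onto. This gives $u$ and $g$ with the first three properties.

Let $s=g/|g|$ where $g\ne0$, and $s=0$ elsewhere. Then
\[
\ip{u-e^{-t\cG}u}{s}\ge\|u\|_1-\|e^{-t\cG}u\|_1\ge0 .
\]
Hence $\ip{\cG u}{s}\ge0$, and $\|g\|_1=\ip gs\le\ip fs\le\|f\|_1$.
\end{proof}

\begin{proposition}\label{onetwo}
Let $k\in\{1,2\}$ and $s\ge0$, with $s+\nu>0$. Each vector-valued $u\in D(G_s^{k/2})$ belongs to $W^{k,2}(\mu)$, and for $\lambda>0$
\[
\|\nabla^ku\|\le C_s\|G_s^{k/2}u\|,\qquad
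\lambda\,\mu\{|\nabla^ku|>\lambda\}\le2C_s\|G_s^{k/2}u\|_1 .
\]
Here $C_s$ is an absolute constant times $(1+K/(s+\nu))^{k/4}$.
\end{proposition}

\begin{proof}
The domain of $G_s^{k/2}$ does not depend on $s$, and $G_s^{k/2}u\to G_0^{k/2}u$ in $L^2$ as $s\to0$. So we may assume $s>0$.

Let $u\in D(L)$. Expanding the square gives $\|Lu\|\le\|G_su\|$. If $u$ has mean zero, then
\[
(s+\nu)\|u\|^2\le s\|u\|^2+\|\nabla u\|^2=\ip{G_su}{u}.
\]
Thus $\|\nabla u\|^2\le\|G_su\|^2/(s+\nu)$, and this holds for any $u\in D(L)$, as one sees by subtracting the mean. Now \eqref{CZ} gives the $L^2$ estimate for $k=2$, and \eqref{Su} gives a bound for $\|Su\|$ in terms of $\|G_su\|$.

Kato's form of the Heinz inequality \cite{Ka} says the following. If $\cG_1$ and $\cG_2$ are maximal accretive, $D(\cG_1)\subset D(\cG_2)$ and $\|\cG_2u\|\le N\|\cG_1u\|$, then $D(\cG_1^{1/2})\subset D(\cG_2^{1/2})$ and $\|\cG_2^{1/2}u\|\le CN^{1/2}\|\cG_1^{1/2}u\|$, with $C$ absolute. Taking $\cG_1=G_s$ and $\cG_2=-S$, we get the $L^2$ estimate for $k=1$.

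Lemma \ref{obst} applies to $\cG=G_s^{k/2}$; for $k=1$ this follows by subordination. Use it to write $\cG u=\cG u'+g$, with $\tau=\lambda/C_s$. The Sobolev function $u'$ satisfies $\nabla^ku'=0$ a.e.\ on $\{u'=0\}$. On this set, $\nabla^ku=\nabla^k\cG^{-1}g$. Chebyshev's inequality then gives
\[
\mu\{|\nabla^ku|>\lambda\}\le\Big(\frac1\tau+\frac{C_s^2\tau}{\lambda^2}\Big)\|\cG u\|_1=\frac{2C_s}\lambda\|\cG u\|_1 .\qedhere
\]
\end{proof}

With $s=m$, this proves \eqref{endpoint} for $k=1,2$. With $s=1$, it shows that
\[
T=\nabla^2G^{-1}
\]
is bounded on $L^2$ and of weak type $(1,1)$, also on vector-valued functions.

\section{Some reductions}\label{red}

Let $U$ be a linear operator, bounded between two $L^2$ spaces of vector-valued functions. We write $U\in\cT(\theta)$ if
\[
\|Uf\|_p\lesssim(p-1)^{-\theta}\|f\|_p,\qquad1<p\le2 .
\]
We write $U\in\cW(\theta)$ if
\[
\|Uf\|\lesssim\|f\|\qquad\text{and}\qquad\mu\{|Uf|>1\}\lesssim\int\Phi_\theta(|f|)\,d\mu .
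\]
Both classes are closed under sums, and the exponents in $\cT$ add under composition. By homogeneity, \eqref{endpoint} will follow from $R_k\in\cW(\theta_k)$. The $L^p$ estimate in Theorem \ref{main} is then a consequence of the next lemma.

\begin{lemma}\label{marc}
Suppose that $\|Uf\|\le N\|f\|$ and $\mu\{|Uf|>1\}\le\int\Psi(|f|)\,d\mu$, where $\Psi\ge0$ and $\Psi(0)=0$. Then for $1<p\le3/2$
\[
\|Uf\|_p^p\lesssim\Big(N^2+\int_1^\infty\Psi(r)\,r^{-p-1}dr\Big)\|f\|_p^p .
\]
In particular, $\cW(\theta)\subset\cT(1+\theta)$.
\end{lemma}

\begin{proof}
Splitting $f$ at the height $\lambda$, we get
\[
\mu\{|Uf|>2\lambda\}\le\int_{|f|>\lambda}\Psi(|f|/\lambda)\,d\mu+\frac{N^2}{\lambda^2}\int_{|f|\le\lambda}|f|^2d\mu .
\]
Multiply by $\lambda^{p-1}$ and integrate in $\lambda$. For $\Psi=\Phi_\theta$, the integral in $r$ is at most $C(p-1)^{-1-\theta}$. The range $3/2<p<2$ is covered by interpolation.
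\end{proof}

Thus $T$, $R_1$ and $R_2$ are in $\cT(1)$. The following is a variant of Yano's extrapolation theorem \cite{Ya}.

\begin{lemma}\label{yano}
If $U\in\cT(\theta)$, then $TU\in\cW(\theta)$.
\end{lemma}

\begin{proof}
Let $f_0=f\one_{\{|f|\le1\}}$, so that $\|Uf_0\|^2\lesssim\|f\|_1$. For $j\ge1$, let $f_j=f\one_{\{2^{j-1}<|f|\le2^j\}}$ and $p_j=1+1/j$. Then
\[
a_j:=\|Uf_j\|_{p_j}^{p_j}\lesssim j^\theta\|f_j\|_1,\qquad\sum_ja_j\lesssim\int\Phi_\theta(|f|)\,d\mu .
\]
The part of $Uf_j$ where $|Uf_j|>2^{-j}$ has $L^1$ norm at most $2a_j$. The remaining part has $L^2$ norm at most $(2^{1-j}a_j)^{1/2}$. Summing in $j$, we find that $Uf=Y+F$ with
\[
\|Y\|_1+\|F\|^2\lesssim\int\Phi_\theta(|f|)\,d\mu .
\]
Now apply the weak type estimate of $T$ to $Y$, and its $L^2$ estimate to $F$.
\end{proof}

Next we commute $G$ with derivatives. Leibniz' rule gives
\begin{equation}\label{comm}
G\nabla^ju=\nabla^jGu+\sum_{i=1}^jB_{ji}\nabla^iu ,
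\end{equation}
where $B_{ji}(x)$ is a linear map between tensor spaces, of norm at most $2^jK_{j-i+1}$, and $B_{11}=M$. Suppose that $u\in D(L)$ and $Gu\in W^{j,2}(\mu)$. Then $u\in W^{j+2,2}_{\rm loc}$, and an induction based on \eqref{comm}, Lemma \ref{domain} and \eqref{CZ} shows that $\nabla^ju\in D(L)$ and $u\in W^{j+2,2}(\mu)$.

The functions in \eqref{ul} satisfy $Gu_l=u_{l-2}+(1-m)u_l$ for $l\ge3$. Starting from Proposition \ref{onetwo}, we conclude that $u_l\in W^{l,2}(\mu)$ for all $l$. Moreover, for $1\le j\le l-2$,
\begin{equation}\label{rec}
\nabla^ju_l=G^{-1}\Big(\nabla^ju_{l-2}+\sum_{i=1}^jB'_{ji}\nabla^iu_l\Big),
\end{equation}
where $B'_{ji}$ equals $B_{ji}$, except that $1-m$ is added when $i=j$. We regard $\nabla^ju_l$ as an operator acting on $f$. By \eqref{ul} and \eqref{gradP},
\begin{equation}\label{half}
\nabla u_l\in\cT(1/2)\quad(l\ge2),\qquad\nabla u_1-\nabla G^{-1/2}f\in\cT(1/2).
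\end{equation}
Indeed, the last operator equals $\pi^{-1/2}\int_0^\infty t^{-1/2}(e^{-mt}-e^{-t})\nabla P_tf\,dt$.

From \eqref{rec} we get $R_3f=T(\nabla u_1+B'_{11}\nabla u_3)$. In view of \eqref{half} and Lemma \ref{yano}, the case $k=3$ is reduced to the following statement.

\begin{proposition}\label{third}
The operator $T\nabla G^{-1/2}$ belongs to $\cW(1/2)$.
\end{proposition}

\section{The case $k=3$}\label{three}

We prove Proposition \ref{third} after three lemmata. For a scalar $f\in L^2$, put
\[
y_t=J_t^2f,\qquad W_t=\sqrt t\,\nabla y_t .
\]

\begin{lemma}\label{square}
{\rm(i)} Let $\Phi\in C^2(\R)$ be even and convex, with $\Phi(0)=0$ and $\Phi''$ bounded. Then
\[
\int_0^\infty\!\!\int\Phi''(y_t)|W_t|^2\,d\mu\,\frac{dt}t\le\int\Phi(f)\,d\mu .
\]
{\rm(ii)} If $\int_0^\infty\|w_t\|^2\,dt/t<\infty$, then the integral
\[
\Lambda w=\int_0^\infty(1-J_t)J_tw_t\,\frac{dt}t
\]
converges in $L^2$, and $\|\Lambda w\|^2\le\frac12\int_0^\infty\|w_t\|^2\,dt/t$.
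\end{lemma}

\begin{proof}
(i) Let $x_t=J_tf$. Then $-t\partial_tx_t=x_t-y_t=tGy_t$. We use that $\Phi'$ is nondecreasing, that $r\Phi'(r)\ge0$, and \eqref{chain}:
\[
-t\frac d{dt}\int\Phi(x_t)\,d\mu=\ip{x_t-y_t}{\Phi'(x_t)}\ge\ip{tGy_t}{\Phi'(y_t)}\ge\int\Phi''(y_t)|W_t|^2d\mu .
\]
Integration against $dt/t$ gives (i).

(ii) Let $z_t=J_t^*v$ with $v\in L^2$. Since $G^*$ is accretive, $\ip{(1-J_t^*)z_t}{J_t^*z_t}\ge0$. Therefore
\[
-\frac t2\frac d{dt}\|z_t\|^2=\ip{(1-J_t^*)z_t}{z_t}\ge\|(1-J_t^*)J_t^*v\|^2 .
\]
So $\int_0^\infty\|(1-J_t^*)J_t^*v\|^2dt/t\le\|v\|^2/2$, and (ii) follows by duality.
\end{proof}

With $\Phi(r)=r^2$, the lemma shows that $\Lambda W$ is well defined and $\|\Lambda W\|\le\|f\|$.

\begin{lemma}\label{model}
One has $\nabla G^{-1/2}f=\frac{16}\pi\Lambda W+Uf$, where $U\in\cT(1/2)$.
\end{lemma}

\begin{proof}
Since $\int_0^\infty z^{1/2}(1+z)^{-4}dz=\pi/16$, we have
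\[
G^{-1/2}f=\frac{16}\pi\int_0^\infty\sqrt t\,(1-J_t)J_ty_t\,\frac{dt}t .
\]
By \eqref{comm}, $\nabla J_t\varphi=J_t\nabla\varphi+tJ_tM\nabla J_t\varphi$ for $\varphi\in W^{1,2}(\mu)$. Hence
\[
\nabla(1-J_t)J_ty_t-(1-J_t)J_t\nabla y_t=t(1-J_t)J_tM\nabla J_t^3f-tJ_tM\nabla J_t^4f .
\]
By \eqref{gradJ}, the $L^p$ norm of the right side is at most $C(p-1)^{-1/2}t^{1/2}(1+t)^{-3}\|f\|_p$. This is integrable against $\sqrt t\,dt/t$, and the lemma follows because $\nabla$ is closed.
\end{proof}

It remains to estimate $\mu\{|T\Lambda W|>1\}$. By linearity and truncation, we may assume that $f$ is bounded, nonnegative and not identically zero. Let $\Theta$ be the even function determined by
\[
\Theta(0)=\Theta'(0)=0,\qquad\Theta''(r)=\frac1{(e+r)\log^{1/2}(e+r)}\quad(r\ge0).
\]
For $r\ge0$ we have $\Theta(r)\lesssim\Phi_{1/2}(r)$ and $\Theta(2r)\le4\Theta(r)$. Moreover,
\begin{equation}\label{Theta}
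\Theta''(r)\simeq1\quad(0\le r\le2),\qquad1/\Theta''(r)\simeq\Theta(r)\quad(r\ge2).
\end{equation}
The second relation is what singles out the exponent $1/2$. We split $\Lambda W=F_0+F_1$, where
\[
F_0=\Lambda\big(W_t\one_{\{y_t\le2\}}\big),\qquad F_1=\Lambda\big(W_t\one_{\{y_t>2\}}\big).
\]
Lemma \ref{square} and \eqref{Theta} immediately give
\begin{equation}\label{F0}
\|F_0\|^2\lesssim\int\Theta(f)\,d\mu .
\end{equation}

To treat $F_1$, let $V\ge0$ be a bounded function and set
\[
H_t=\big(1+t(G+V)\big)^{-1},\qquad N_t=tVH_t,\qquad\Pi=V(G+V)^{-1}.
\]
These operators are positive, and $H_t\le J_t$, by the Feynman--Kac formula. One may think of $\Pi\varphi$ as the distribution of the point where a particle with initial distribution $\varphi$ is killed by $V$. If $\varphi\ge0$ and $z=(G+V)^{-1}\varphi$, then $\int Gz\,d\mu=\int z\,d\mu\ge0$. So $\Pi$ is a contraction in the $L^1$ norm. The resolvent identities read
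\begin{equation}\label{res}
J_t=H_t+J_tN_t,\qquad\Pi=N_t+\Pi H_t .
\end{equation}
In particular $N_t\le\Pi$, and $N_t$ is also a contraction in the $L^1$ norm.

\begin{lemma}\label{kill}
If $\Pi f\le1$, then $\|\Pi F_1\|_1\le C\int\Theta(f)\,d\mu$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $\omega_t=(N_tJ_t)^*1$. Then $0\le\omega_t\le1$, and $\|N_tJ_t\varphi\|_1=\int\omega_t\varphi\,d\mu$ for $\varphi\ge0$. From \eqref{res} we get $\Pi(1-J_t)=(1-\Pi J_t)N_t$, and therefore
\[
\|\Pi(1-J_t)J_tw\|_1\le2\int\omega_t|w|\,d\mu
\]
for vector-valued $w$. Since $2\omega_t|W_t|\le\Theta''(y_t)|W_t|^2+\omega_t/\Theta''(y_t)$, Lemma \ref{square} and \eqref{Theta} lead to
\begin{equation}\label{k1}
\|\Pi F_1\|_1\lesssim\int\Theta(f)\,d\mu+\int_0^\infty\!\!\int_{\{y_t>2\}}\omega_t\,\Theta(y_t)\,d\mu\,\frac{dt}t .
\end{equation}

The hypothesis gives $N_tf\le1$. So $y_t=J_tH_tf+J_t^2N_tf\le J_tH_tf+1$, and $y_t\le2J_tH_tf$ wherever $y_t>2$. The positive operator $J_tH_t$ satisfies $J_tH_t1\le1$, and $\Theta$ is convex with $\Theta(0)=0$. Jensen's inequality thus gives
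\[
\Theta(y_t)\le4J_tH_t\varphi\quad\text{on }\{y_t>2\},\qquad\text{where }\varphi=\Theta(f).
\]
The last term in \eqref{k1} is then at most $4\int_0^\infty\|N_tJ_t^2H_t\varphi\|_1\,dt/t$.

By \eqref{res}, $J_t^2=H_t^2+J_tN_tH_t+J_t^2N_t$. As $J_t$ and $N_t$ contract the $L^1$ norm,
\[
\|N_tJ_t^2H_t\varphi\|_1\le\sum_{j=2}^4\int tVH_t^j\varphi\,d\mu .
\]
Finally, $\int_0^\infty H_t^j\,dt=(j-1)^{-1}(G+V)^{-1}$ for $j\ge2$. Hence
\[
\int_0^\infty\|N_tJ_t^2H_t\varphi\|_1\frac{dt}t\le\Big(1+\frac12+\frac13\Big)\|\Pi\varphi\|_1\le2\int\Theta(f)\,d\mu ,
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{third}]
Observe that $F_1$ does not depend on $V$. Choose $\eta>0$ with $\eta\|F_1\|_1\le\|f\|_1$, and let $f'=f+\eta|F_1|$. Lemma \ref{obst}, with $\cG=G$ and $\tau=1$, gives
\[
f'=Gu+g,\qquad|g|\le1,\qquad\mu\{u\ne0\}\le2\|f\|_1 .
\]
We claim that $u\ge0$. Let $u^-=\max(-u,0)$. On $\{u<0\}$ we have $Gu=f'+1>0$, so $\ip{Gu}{u^-}\ge0$. On the other hand, $P_t$ is a positive contraction, so $\ip{Lu}{u^-}\ge0$ and $\ip{Gu}{u^-}\le-\|u^-\|^2$. The claim follows.

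For $\varepsilon>0$, take $V=1/(u+\varepsilon)$. Then
\[
(G+V)(u+\varepsilon)=f'-g+\varepsilon+1\ge f' .
\]
Consequently $(G+V)^{-1}f'\le u+\varepsilon$ and $\Pi f'\le1$. Put $Z_\varepsilon=(G+V)^{-1}F_1$ and $Y_\varepsilon=\Pi F_1$. Since $\eta|F_1|\le f'$, we have
\[
F_1=GZ_\varepsilon+Y_\varepsilon,\qquad|Z_\varepsilon|\le(u+\varepsilon)/\eta,\qquad|Y_\varepsilon|\le1/\eta .
\]
Since $f\le f'$, Lemma \ref{kill} applies and gives $\|Y_\varepsilon\|_1\lesssim\int\Theta(f)\,d\mu$.

Along some sequence $\varepsilon\to0$, the functions $Y_\varepsilon$ converge weakly in $L^2$ to a limit $Y$. Then $Z_\varepsilon$ converges weakly to $Z=G^{-1}(F_1-Y)\in D(L)$. The bounds are convex conditions and survive in the limit:
\[
\|Y\|_1\lesssim\int\Theta(f)\,d\mu,\qquad|Z|\le u/\eta .
\]
In particular $Z$ vanishes on $\{u=0\}$, and so does $\nabla^2Z$, almost everywhere. Now
\[
T\Lambda W=\nabla^2Z+TY+TF_0 .
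\]
Proposition \ref{onetwo} and \eqref{F0} give
\[
\mu\{|T\Lambda W|>1\}\le\mu\{u\ne0\}+C\|Y\|_1+C\|F_0\|^2\lesssim\int\Phi_{1/2}(f)\,d\mu .
\]
Thus $f\mapsto T\Lambda W$ belongs to $\cW(1/2)$. Lemmata \ref{model} and \ref{yano} finish the proof.
\end{proof}

We have shown that $R_3\in\cW(1/2)$. By Lemma \ref{marc}, also $R_3\in\cT(3/2)$.

\section{The case $k>3$}\label{high}

\begin{lemma}\label{ind}
Let $j\ge2$. If $1\le i\le j\le l$ and $l-j$ is even, then $\nabla^iu_l\in\cT(j/2)$.
\end{lemma}

\begin{proof}
For $i=1$ this is contained in \eqref{half}. For $l\ge3$, formula \eqref{rec} gives
\[
\nabla^2u_l=\nabla G^{-1}\big(\nabla u_{l-2}+B'_{11}\nabla u_l\big),\qquad
\nabla^3u_l=T\big(\nabla u_{l-2}+B'_{11}\nabla u_l\big).
\]
Here $T\in\cT(1)$, and $\nabla G^{-1}\in\cT(1/2)$ on vector-valued functions, because $G^{-1}=J_1+J_1G^{-1}$ and \eqref{gradJ} holds. For $l\ge4$ the expression in parentheses is in $\cT(1/2)$. For $l=3$ it is in $\cT(1)$, since $R_1\in\cT(1)$. Together with $R_2\in\cT(1)$ and $R_3\in\cT(3/2)$, this settles $j=2$ and $j=3$.

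Suppose that the lemma holds for $j$, and let $l\ge j+2$ with $l-j$ even. Only $i=j+1$ and $i=j+2$ need to be considered. By \eqref{rec},
\begin{equation}\label{last}
\nabla^iu_l=T\Big(\nabla^{i-2}u_{l-2}+\sum_{h=1}^{i-2}B'_{i-2,h}\nabla^hu_l\Big).
\end{equation}
The expression in parentheses is in $\cT(j/2)$, so $\nabla^iu_l\in\cT(j/2+1)$.
\end{proof}

Let $k\ge4$. Formula \eqref{last} with $i=l=k$, and Lemma \ref{ind} with $j=k-2$, show that $R_k=TU$ with $U\in\cT((k-2)/2)$. Lemma \ref{yano} then gives $R_k\in\cW((k-2)/2)$. Commutators of order larger than $k-2$ have not been used, so the constants depend only on the stated parameters. This ends the proof of Theorem \ref{main}.

\section{A lower bound for $k>2$}\label{lower}

We prove Theorem \ref{sharp} by magnifying the operator near suitable distant points. Fix $1<p\le2$, and let $N_p$ be the norm of $R_k$ on $L^p$. The moment inequality $\|G_m^{1/2}g\|_p^2\le C\|g\|_p\|G_mg\|_p$ holds with an absolute constant, since $-G_m$ generates contractions. With $j=\lfloor k/2\rfloor$, it implies that
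\begin{equation}\label{apriori}
\|\nabla^ku\|_p\le CN_p\,\|G_m^ju\|_p^{1/2}\,\|G_m^{k-j}u\|_p^{1/2},\qquad u\in C_c^\infty .
\end{equation}
Only differential operators occur here.

Let $w=\nabla\log\rho$. There exist points $z_i$ with $|z_i|\to\infty$ and $|w(z_i)|\ge a|z_i|$. Otherwise we would have $\log\rho(x)\ge-a|x|^2/2-O(1+|x|)$, contrary to the hypothesis on $\mu$. Let $x_i$ maximize $|w(x)|(1-|x-z_i|)$ over the ball $|x-z_i|\le1$. Put $r_i=|w(x_i)|$ and $d_i=1-|x_i-z_i|$. Then $r_i\ge r_id_i\ge a|z_i|$, and by maximality
\[
|w(x_i+y/r_i)|\le\frac{r_i}{1-|y|/(r_id_i)},\qquad|y|<r_id_i .
\]
Define
\[
\rho_i(y)=\frac{\rho(x_i+y/r_i)}{\rho(x_i)},\qquad b_i(y)=\frac{b(x_i+y/r_i)}{r_i}.
\]
These satisfy $\Delta\rho_i=\dv(b_i\rho_i)$. By (h1), the vectors $b_i(0)$ stay bounded, and all derivatives of $b_i$ tend to $0$ uniformly. The functions $\log\rho_i$ are locally uniformly bounded. By elliptic regularity, we can pass to a subsequence such that $b_i\to\beta$ and $\rho_i\to\rho_\infty$ in $C^\infty_{\rm loc}$. Here $\beta$ is a constant vector, and
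\[
\Delta\rho_\infty=\beta\cdot\nabla\rho_\infty,\qquad\rho_\infty(0)=1,\qquad|\nabla\log\rho_\infty|\le1 .
\]
Further, $\xi=\nabla\log\rho_\infty(0)$ is a unit vector.

The function $\rho_\infty-\xi\cdot\nabla\rho_\infty$ is a nonnegative solution of the same equation, and it vanishes at $0$. By the strong maximum principle, it vanishes identically. This forces $\nabla\log\rho_\infty\equiv\xi$. Thus $\rho_\infty(y)=e^{\xi\cdot y}$ and $\beta\cdot\xi=1$.

Now take $u(x)=\varphi(r_i(x-x_i))$ in \eqref{apriori}, with $\varphi\in C_c^\infty$. After the change of variables, both sides carry the same factor $r_i^{k-n/p}\rho(x_i)^{1/p}$. Letting $i\to\infty$, we obtain
\[
\|\nabla^k\varphi\|_*\le CN_p\,\|L_\infty^j\varphi\|_*^{1/2}\,\|L_\infty^{k-j}\varphi\|_*^{1/2},
\]
where $L_\infty=\Delta+\beta\cdot\nabla$ and $\|\cdot\|_*$ is the norm of $L^p(e^{\xi\cdot y}dy)$. Choose $\varphi(y)=e^{-\xi\cdot y/p}\chi(y/R)$. The exponential is an eigenfunction of $L_\infty$ with eigenvalue $-(p-1)/p^2$, and each derivative falling on the cutoff produces a factor $1/R$. Dividing by $R^{n/p}$ and letting $R\to\infty$, we arrive at
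\[
p^{-k}\le CN_p\Big(\frac{p-1}{p^2}\Big)^{k/2},\qquad\text{that is,}\qquad N_p\ge c\,(p-1)^{-k/2}.
\]

Suppose finally that \eqref{endpoint} holds for a function $\Psi$ as in Theorem \ref{sharp}. Since $\theta_k=k/2-1$, Lemma \ref{marc} gives $N_p^p=o((p-1)^{-k/2})$ as $p\to1$. This contradicts the lower bound. The choice $\Psi(r)=r$ shows that $R_k$ is not of weak type $(1,1)$ for $k\ge3$, and Theorem \ref{sharp} follows.

\end{document}
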